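\documentclass[11pt]{amsart}
\usepackage{amsfonts,amssymb,amsmath,amsthm}
\usepackage{geometry}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\def\R{\mathbb R}
\def\e{\varepsilon}
\def\l{\lambda}
\def\p{\partial}
\def\A{\mathsf A}
\def\B{\mathsf B}
\def\M{\mathsf M}
\def\K{\mathcal K}
\def\U{\mathcal U}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\Id}{Id}
\newcommand{\step}[1]{\medskip\noindent$\bullet$ \textit{#1}}

\title{Partial regularity for stable matchings without transfers}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We study Gale--Shapley stable matchings between two smooth densities on $\R^n$, where each side of the market has its own utility function. Under twist and nondegeneracy conditions on the preferences, we show that every stable matching is given by a smooth diffeomorphism between two open sets of full measure.
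\end{abstract}

\maketitle

\section{Introduction}

Two basic questions about a large matching market are whether the type of an agent determines the type of the partner, and whether it does so smoothly.

Let the two sides of the market be described by probability densities $f$ and $g$ on bounded open sets $X,Y\subset\R^n$, $n\ge2$. An agent $x$ ranks the other side according to a utility $u(x,\cdot)$, and an agent $y$ according to a utility $v(\cdot,y)$. A \emph{matching} is a measure $\gamma$ on $X\times Y$ with marginals $f$ and $g$. It is \emph{stable}, in the sense of Gale and Shapley \cite{GS}, if its support $\Gamma\subset\overline X\times\overline Y$ contains no two points $(x,y)$, $(\tilde x,\tilde y)$ such that
\begin{equation}\label{eq:block}
u(x,\tilde y)>u(x,y)\qquad\text{and}\qquad v(x,\tilde y)>v(\tilde x,\tilde y).
\end{equation}
For continuous utilities, stable matchings exist and arise as limits of stable matchings of finite markets \cite{GK}.

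If the partners are instead allowed to transfer utility to each other, stable matchings are the optimal transport plans for the cost $-(u+v)$, and both questions are well understood. A twist condition forces the plan to be induced by a map \cite{Br,CMN}. This map is smooth under restrictive assumptions on the cost and on the domains \cite{Ca,MTW}, and may be discontinuous without them \cite{Lo}. After the work \cite{Fi,FK} on the quadratic cost, De Philippis and Figalli \cite{DF} obtained the following general result.

\begin{theorem}\label{thm:DF}
Let $f$ and $g$ be smooth and bounded between positive constants, and let the cost be smooth up to the boundary, twisted in both variables, and with invertible mixed Hessian. Then the optimal map is a smooth diffeomorphism between open subsets of $X$ and $Y$ of full measure.
\end{theorem}

When transfers are possible but imperfect, one is led to generated Jacobian equations \cite{NS,GuK}, and Jhaveri \cite{Jh} extended Theorem \ref{thm:DF} to that setting. In all these results the payoff of an agent is a supremum of smooth functions, hence semiconvex, and solves an elliptic equation of Monge--Amp\`ere type.

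This structure is lost in the original model \eqref{eq:block}, where there are no transfers at all. The case in which one side has finitely many types is treated in \cite{AL}. For aligned preferences, that is $u=v$, stable matchings can be obtained as limits of optimal plans \cite{ERS}; see the same paper for an account of work of P\k{e}ski, who described a particular aligned market by partial differential equations. For two different utilities there is in general no functional to optimize, and we are not aware of an answer to either question in dimension $n\geq2$.

In this paper we answer both. We make the following assumptions on the preferences.
\begin{enumerate}
\item[{\bf (P0)}] $u$ and $v$ are $C^\infty$ near $\overline X\times\overline Y$, and $D_yu$, $D_xv$ do not vanish there.
\item[{\bf (P1)}] Let $x\in X$, $y,\tilde y\in\overline Y$, $\l>0$ and $\tilde\l\ge0$. If $u(x,y)=u(x,\tilde y)$ and
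\[
(D_xu+\l D_xv)(x,y)=(D_xu+\tilde\l D_xv)(x,\tilde y),
\]
then $y=\tilde y$.
\item[{\bf (P2)}] The same holds with the roles of $(x,X,u)$ and $(y,Y,v)$ exchanged.
\item[{\bf (P3)}] At each point of $X\times Y$ and for each $\l>0$, the bilinear form $D_{xy}u+\l D_{xy}v$ is nondegenerate on $\ker D_xv\times\ker D_yu$.
\end{enumerate}
These are the counterparts of the twist and nondegeneracy conditions in Theorem \ref{thm:DF}. Our results read as follows.

\begin{theorem}\label{thm:pure}
Assume {\bf (P0)} and {\bf (P1)}, let $f$ and $g$ be arbitrary probability densities, and let $\gamma$ be a stable matching. Then for $f$-a.e.\ $x$ there is exactly one $y$ with $(x,y)\in\Gamma$.
\end{theorem}

\begin{theorem}\label{thm:main}
Assume {\bf (P0)}--{\bf (P3)}, let $f\in C^\infty(X)$ and $g\in C^\infty(Y)$ be positive probability densities, and let $\gamma$ be a stable matching. Then there are relatively closed null sets $\Sigma_X\subset X$, $\Sigma_Y\subset Y$ and a $C^\infty$ diffeomorphism $T:X\setminus\Sigma_X\to Y\setminus\Sigma_Y$ such that $\gamma=(\Id\times T)_\sharp f$.
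\end{theorem}

To illustrate the assumptions, write $x=(x',x_n)$ and consider
\begin{equation}\label{eq:example}
u(x,y)=y_n+x'\cdot y',\qquad v(x,y)=x_n+x'\cdot \mathsf Ry',
\end{equation}
with $\mathsf R$ a square matrix. The last coordinate is a quality on which everybody agrees, and the others are traits which the two sides value differently. Then {\bf (P0)}--{\bf (P3)} hold whenever $\mathsf R$ has no negative real eigenvalue. A joint condition on $u$ and $v$ is necessary. Indeed, for $\mathsf R=-\Id$ every measure carried by the hypersurface $\{x_n=y_n+x'\cdot y'\}$ is stable, because the two gains in \eqref{eq:block} add up to zero. Such a measure can have smooth marginals and give zero mass to every graph. The singular sets cannot be removed either, as one sees by taking $X$ connected and $Y$ disconnected.

As in \cite{DF}, we combine a blow-up at almost every point with a local regularity theorem. In our setting the payoff $U(x)=u(x,T(x))$ is not known to be semiconvex. Its equation is elliptic only along the hyperplanes $\ker D_xv(x,T(x))$, which depend on the solution and need not be integrable (Remark \ref{rem:contact}). We obtain the blow-up by showing that large pieces of $\Gamma$ are intrinsic Lipschitz graphs in a Heisenberg group, to which Vittone's Rademacher theorem \cite{Vi} applies. The local theorem rests on a cancellation (Lemma \ref{lem:L}) which makes the linearized equation hypoelliptic at every blow-up.

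Section \ref{sect:prel} contains the equation, its scaling, and the results we quote. In Section \ref{sect:proofs} we prove Theorem \ref{thm:pure} and deduce Theorem \ref{thm:main} from Theorems \ref{thm:blow} and \ref{thm:reg}. The first of these is proved in Section \ref{sect:blow}, and the second in Sections \ref{sect:comp} and \ref{sect:reg}.

\section{Notation and preliminaries}\label{sect:prel}

We set $m:=n-1$, $\delta_r(x):=(rx',r^2x_n)$, and $Q_r:=\{|x'|<r,\ |x_n|<r^2\}$. If $(x,y)\in\Gamma$ we say that $x$ and $y$ are \emph{partners}. Since $\Gamma$ is compact, every point in the support of $f$ or of $g$ has at least one partner. We use stability in the form
\begin{equation}\label{eq:stab}
(x,y),(\tilde x,\tilde y)\in\Gamma,\quad v(x,\tilde y)>v(\tilde x,\tilde y)\qquad\Longrightarrow\qquad u(x,y)\ge u(x,\tilde y).
\end{equation}

Given a smooth function $\Phi$ of $x$, consider the system
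\begin{equation}\label{eq:foc}
\Phi(x)=u(x,y),\qquad D\Phi(x)=D_xu(x,y)+\l D_xv(x,y)
\end{equation}
in the unknowns $y$ and $\l>0$. By {\bf (P3)} the right hand side is a local diffeomorphism in $(y,\l)$. So, near a given solution, \eqref{eq:foc} determines $y=:T_\Phi(x)$ and $\l$ as smooth functions of $(x,\Phi(x),D\Phi(x))$. Differentiating \eqref{eq:foc} gives
\[
D_yu\,DT_\Phi=\l D_xv,\qquad D^2\Phi-D_{xx}u-\l D_{xx}v=(D_{xy}u+\l D_{xy}v)DT_\Phi+D_xv\otimes D\l.
\]
In particular $DT_\Phi$ maps $\ker D_xv$ into $\ker D_yu$. When $v_{x_n},u_{y_n}>0$ these hyperplanes have the bases $\xi_i:=e_i-(v_{x_i}/v_{x_n})e_n$ and $\eta_i:=e_i-(u_{y_i}/u_{y_n})e_n$, $1\le i\le m$, and we find
\begin{equation}\label{eq:jac}
\det DT_\Phi=\l\,\frac{v_{x_n}}{u_{y_n}}\,
\frac{\det\big[(D^2\Phi-D_{xx}u-\l D_{xx}v)(\xi_i,\xi_k)\big]}{\det\big[(D_{xy}u+\l D_{xy}v)(\xi_i,\eta_k)\big]}.
\end{equation}
The equation for the payoff is $F[U]=0$, where
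\[
F[\Phi]:=\log\big(g(T_\Phi)\,|\det DT_\Phi|/f\big).
\]

A \emph{model market} is one in which $f,g$ are positive constants on $\R^n$ and
\[
u=y_n+a(x',y'),\qquad v=x_n+b(x',y'),
\]
with $a,b$ quadratic forms on $\R^{2m}$. A \emph{parabola} is a function $P(x)=\l x_n+P_0(x')$ with $P_0$ a polynomial of degree at most two. We denote by $P^h$ the parabola obtained by discarding the affine part of $P_0$, and call $P$ homogeneous if $P=P^h$. We say that $P$ is \emph{admissible} if
\[
\l>0,\qquad \B:=D_{x'y'}(a+\l b)\ \text{ is invertible},\qquad \A:=D^2P_0-D_{x'x'}(a+\l b)>0.
\]
A model market together with an admissible parabola is a \emph{model}. Models form an open subset of a finite dimensional space. In a model, $y=T_P(x)$ is given by
\[
DP_0(x')=D_{x'}(a+\l b)(x',y'),\qquad y_n=P(x)-a(x',y').
\]
Thus $y'$ is an affine function of $x'$ with linear part $\B^{-1}\A$, and $T_P$ is a diffeomorphism of $\R^n$. The vectors $\xi_i$ become the vector fields
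\[
Z_i:=\p_i+q_i(x')\p_n,\qquad q(x'):=-D_{x'}b\big(x',T_P(x)'\big),
\]
where $q$ is affine.

\begin{lemma}\label{lem:L}
In a model, $F[P]$ is constant and the linearization of $F$ at $P$ is
\[
L=\sum_{i,k=1}^m(\A^{-1})_{ik}Z_iZ_k+\frac1\l\,\p_n .
\]
\end{lemma}

\begin{proof}
For $\Phi=P+t\varphi$ the multiplier in \eqref{eq:foc} is $\l+t\p_n\varphi$. The Hessians of $P$, $u$, $v$ do not involve the last coordinates, so by \eqref{eq:jac} $F[P]$ is constant and
\[
L\varphi=\sum(\A^{-1})_{ik}D^2\varphi(Z_i,Z_k)+\Big(\frac1\l-\tr(\A^{-1}D_{x'x'}b)-\tr(\B^{-1}D_{x'y'}b)\Big)\p_n\varphi .
\]
Now $D^2\varphi(Z_i,Z_k)=Z_iZ_k\varphi-\p_iq_k\,\p_n\varphi$ and $-Dq=D_{x'x'}b+(D_{x'y'}b)\B^{-1}\A$. Hence the two traces cancel.
\end{proof}

\begin{remark}\label{rem:contact}
In \eqref{eq:example} take $n=3$, $\mathsf R$ the rotation by $\pi/2$, and $P=x_3+|x'|^2/2$. Then $q(x')=-(\Id+\mathsf R)x'/2$ and $[Z_1,Z_2]\neq0$. So the indifference planes of the stable matching $T_P$ form a contact structure. If $u=v$ this cannot happen, since by \eqref{eq:foc} they are tangent to the level sets of the payoff.
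\end{remark}

The fields $Z_i$ and $\p_n$ are left invariant for the group law
\[
x\circ z:=\big(x'+z',\,x_n+z_n+(q(x')-q(0))\cdot z'\big).
\]
In the coordinates $(z',z_n-q(0)\cdot z')$ the maps $\delta_r$ are group automorphisms, which we call the group dilations. With respect to them $Z_i$ has weight one, while $\p_n$ and $L$ have weight two. We put $\|z\|:=|z'|+|z_n-q(0)\cdot z'|^{1/2}$, so that
\begin{equation}\label{eq:gauge}
\|x^{-1}\circ z\|=|z'-x'|+|z_n-x_n-q(x')\cdot(z'-x')|^{1/2},
\end{equation}
and we write $(\chi*\psi)(x):=\int\chi(z)\psi(z^{-1}\circ x)\,dz$.

\begin{lemma}\label{lem:linear}
{\rm (a)} Continuous viscosity solutions of $Lw+R=0$, with $R$ smooth, are smooth. They satisfy interior estimates of all orders, uniformly over compact sets of models.

{\rm (b)} There is a function $\K\ge0$, smooth away from the origin and homogeneous of degree $1-n$ under the group dilations, such that $L(\chi*\K)=-\chi$ for $\chi\in C_c^\infty$. It depends continuously on the model in $C^\infty_{\rm loc}(\R^n\setminus\{0\})$.
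\end{lemma}

\begin{proof}
Viscosity solutions are distributional solutions \cite{Is}. Since $Z_1,\dots,Z_m,\p_n$ span $\R^n$, both $L$ and its transpose are hypoelliptic \cite{Ho}. The estimates are uniform because every $L$ is the image of one operator, the heat operator of the free step two group on $m$ generators, under a surjective homomorphism which depends smoothly on the model.

Existence and uniqueness of a homogeneous fundamental solution is \cite[Theorem 2.1]{Fo}. It is nonnegative by the weak maximum principle, which holds because $L(x_1^2)>0$. Suppose that $\max_{\|z\|=1}\K$ were unbounded along a convergent sequence of models. Dividing by this maximum and using (a), we would find in the limit a nonzero solution of $Lw=0$ on $\R^n$ with negative homogeneity, against hypoellipticity. Continuity now follows from (a) and uniqueness.
\end{proof}

Model markets arise by scaling. For $p=(x_p,y_p)\in X\times Y$ choose linear isomorphisms $I_p,J_p$ of $\R^n$, locally smooth in $p$, with $D_xv(p)\cdot I_px=x_n$ and $D_yu(p)\cdot J_py=y_n$. The \emph{market $(p,r)$} is the original one written in the coordinates $(x,y)$ defined by $\hat x=x_p+I_p\delta_rx$, $\hat y=y_p+J_p\delta_ry$, with utilities
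\[
\begin{split}
u^{p,r}(x,y)&:=r^{-2}\big(u(\hat x,\hat y)-u(p)-D_xu(p)\cdot(\hat x-x_p)\big),\\
v^{p,r}(x,y)&:=r^{-2}\big(v(\hat x,\hat y)-v(p)-D_yv(p)\cdot(\hat y-y_p)\big),
\end{split}
\]
and densities $|\det I_p|f(\hat x)$, $|\det J_p|g(\hat y)$. The preferences are unchanged, so $r^{-n-1}\gamma$ is a stable matching for this market. We write $E^{p,r}$ for a set $E\subset\Gamma$ seen in the new coordinates. By Taylor's formula the rescaled data extend smoothly to $r=0$, where they form a model market. We call it the \emph{model market at $p$}. By {\bf (P3)}, its matrix $\B$ is invertible for every $\l>0$.

Finally, let $\mathbb H^m=\R^{2m}\times\R$ be the Heisenberg group, with product $(h,t)(\tilde h,\tilde t)=(h+\tilde h,t+\tilde t+\frac12\omega(h,\tilde h))$, where $\omega$ is the standard symplectic form. Its dilations are $(h,t)\mapsto(rh,r^2t)$ and its contact form is $\tau_0=dt-\frac12\omega(h,dh)$. Hausdorff measures on $\mathbb H^m$ refer to a homogeneous distance.

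\begin{theorem}\label{thm:V}
Let $V\subset\R^{2m}$ be a Lagrangian subspace, $c>0$, and let $\mathcal E\subset\mathbb H^m$ be a compact set such that
\begin{equation}\label{eq:cone}
\dist(h,V)+|t|^{1/2}\ge c|h|\qquad\text{whenever }(h,t)=e^{-1}\tilde e,\quad e,\tilde e\in\mathcal E.
\end{equation}
Then $\mathcal H^{n+1}(\mathcal E)<\infty$. For $\mathcal H^{n+1}$-a.e.\ $e\in\mathcal E$ there is an $m$-dimensional subspace $H\subset\R^{2m}$ such that the dilates of $e^{-1}\mathcal E$ by $1/r$ converge to $H\times\R$, in the sense of Kuratowski, as $r\to0$.
\end{theorem}

Indeed, \eqref{eq:cone} says that $\mathcal E$ is an intrinsic Lipschitz graph of codimension $m$. By \cite[Theorems 1.5 and 1.1]{Vi} it lies in an entire such graph, whose blow-up at almost every point is a subgroup $H\times\R$. Entire graphs are Ahlfors regular of dimension $m+2=n+1$ \cite{FS}, so $\mathcal E$ has the same blow-up at its density points.

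\section{The first order condition and proof of the results}\label{sect:proofs}

Although the payoff is not semiconvex, it is locally monotone up to a linear function. This is enough to derive \eqref{eq:foc} almost everywhere.

By {\bf (P0)} we can cover $\Gamma$ with finitely many products of open balls $O=O_X\times O_Y$ such that, on each $O$, $D_xv\cdot\xi\geq c|\xi|$ for $\xi$ in some open convex cone, and similarly for $D_yu$. For $z\in O_X$ define
\[
U_O(z):=\sup\big\{u(z,y):\ (x,y)\in\Gamma\cap O,\ v(z,y)>v(x,y)\big\},
\]
with the convention that $\sup\emptyset$ is a constant smaller than all values of $u$. Define $V_O$ on $O_Y$ symmetrically. By \eqref{eq:stab} and by the definition,
\begin{align}
u(x,y)&\ge U_O(x)&&\text{if }(x,y)\in\Gamma,\ x\in O_X,\label{eq:Ua}\\
U_O(z)&\ge u(z,y)&&\text{if }(x,y)\in\Gamma\cap O,\ v(z,y)>v(x,y).\label{eq:Ub}
\end{align}

\begin{lemma}\label{lem:foc}
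The function $U_O$ is differentiable a.e. If it is differentiable at $x$ and $(x,y)\in\Gamma\cap O$, then \eqref{eq:foc} holds with $\Phi=U_O$ and some $\l=\l(x,y)\ge0$. Moreover $\l>0$ at $\gamma$-a.e.\ point of $O$.
\end{lemma}

\begin{proof}
For $\xi$ in the cone, moving from $z$ to $z+\xi$ enlarges the set of competitors, so $U_O(z+\xi)\ge U_O(z)-C|\xi|$. Hence $U_O$ plus a linear function is monotone with respect to a cone with nonempty interior, and is differentiable a.e.\ by \cite{CC}. Let $x$ be a point of differentiability and $(x,y)\in\Gamma\cap O$. By \eqref{eq:Ua} and \eqref{eq:Ub}, $U_O-u(\cdot,y)$ vanishes at $x$ and is nonnegative on $\{v(\cdot,y)>v(x,y)\}$. This gives \eqref{eq:foc} with $\l\ge0$. In the same way, if $V_O$ is differentiable at $y$ then $V_O(y)=v(x,y)$ and $DV_O(y)=D_yv+\l^*D_yu$ with $\l^*\geq0$.

At $\gamma$-a.e.\ $(x,y)\in O$ both statements apply, and $x$, $y$ are density points of the two projections of $\Gamma\cap O$. Suppose that $\l=0$ at such a point. Choose $\xi,\eta$ with $D_xv\cdot\xi=\l^*+1$ and $D_yu\cdot\eta=1$. The two projections contain points $x_t=x+t\xi+o(t)$ and $y_t=y+t\eta+o(t)$ at which $U_O$ and $V_O$ are differentiable. These points have partners which give them utility $U_O(x_t)$ and $V_O(y_t)$. But
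\[
u(x_t,y_t)-U_O(x_t)=t+o(t),\qquad v(x_t,y_t)-V_O(y_t)=t+o(t),
\]
which contradicts stability for small $t>0$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:pure}]
At a.e.\ $x$ all the functions $U_O$ defined there are differentiable, and any two with the same value have the same gradient. By Lemma \ref{lem:foc}, for $f$-a.e.\ such $x$ there are $O$ and $(x,y)\in\Gamma\cap O$ with $\l>0$. Let $\tilde y$ be any partner of $x$, say $(x,\tilde y)\in\tilde O$. By \eqref{eq:Ua},
\[
u(x,y)\ge U_{\tilde O}(x)=u(x,\tilde y)\ge U_O(x)=u(x,y).
\]
Therefore $DU_O(x)=DU_{\tilde O}(x)$, and {\bf (P1)} gives $\tilde y=y$.
\end{proof}

We call $p\in\Gamma\cap(X\times Y)$ a \emph{regular point} if the model market at $p$ has an admissible homogeneous parabola $P$ with the following property: whenever $r_j\to0$, $(x_j,y_j)\in\Gamma^{p,r_j}$, and one of the sequences $x_j$, $y_j$ is bounded, then both are bounded and $y_j-T_P(x_j)\to0$.

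\begin{proof}[Proof of Theorem \ref{thm:main}]
By Theorem \ref{thm:blow}, $\gamma$-a.e.\ point is regular. For each regular point $p$, Theorem \ref{thm:reg} gives a smooth diffeomorphism $T:\U_p\to\mathcal V_p$ between neighborhoods of $x_p$ and $y_p$, such that $x$ and $T(x)$ are each other's only partner for all $x\in\U_p$. These maps therefore patch together into a diffeomorphism from $\bigcup_p\U_p$ onto $\bigcup_p\mathcal V_p$. The two open sets carry all the mass of $f$ and $g$. Since $f,g>0$, their complements $\Sigma_X$ and $\Sigma_Y$ are null.
\end{proof}

\section{Blow-up at almost every point}\label{sect:blow}

The next result replaces Alexandrov's theorem. In optimal transport, monotonicity makes the support of an optimal plan a Lipschitz graph in suitable coordinates \cite{MPW}. Here monotonicity holds only in the directions tangent to the indifference surfaces, and we get an intrinsic Lipschitz graph.

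\begin{theorem}\label{thm:blow}
Under the assumptions of Theorem \ref{thm:main}, $\gamma$-a.e.\ point is regular.
\end{theorem}

\begin{proof}
We use Lemma \ref{lem:foc}, Theorem \ref{thm:pure} and its symmetric version, and the theorems of Lusin and Egorov. Up to a $\gamma$-null set, $\Gamma$ is then a countable union of compact sets $E\subset\Gamma\cap O\cap(X\times Y)$ with the following properties: the two components of each point of $E$ have no other partner; $\l$ is positive and continuous on $E$; and the remainder in the first order expansion of $U_O$ at $x$ is $o(|z-x|)$, uniformly for $(x,y)\in E$. It suffices to fix $\bar p\in E$ and prove the claim in a neighborhood of $\bar p$ in $E$.

For $p=(x,y)$ and $\tilde p=(\tilde x,\tilde y)$ we write $\Delta=(\Delta x,\Delta y):=\tilde p-p$ and
\[
\alpha:=D_xv(p)\cdot\Delta x,\qquad\beta:=D_yu(p)\cdot\Delta y,\qquad d(p,\tilde p):=|\Delta|+|\alpha|^{1/2}+|\beta|^{1/2}.
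\]
Thus $\tilde p$ has bounded coordinates in the market $(p,r)$ exactly when $d(p,\tilde p)=O(r)$.

\step{Step 1: An approximate exchange rate.} We claim that, uniformly for $p,\tilde p\in E$ as $|\Delta|\to0$,
\begin{equation}\label{eq:wedge}
u(\tilde x,\tilde y)-u(\tilde x,y)\ge\l(p)\big(v(\tilde x,y)-v(x,y)\big)-o(1)\,|v(\tilde x,y)-v(x,y)|.
\end{equation}
Fix a vector $\xi$ in the cone associated with $O$, and let $t$ solve $v(\tilde x+t\xi,y)=v(x,y)$. Then
\[
t\,D_xv(p)\cdot\xi=-(1+o(1))\big(v(\tilde x,y)-v(x,y)\big).
\]
By \eqref{eq:Ub}, $U_O(\tilde x+s\xi)\ge u(\tilde x+s\xi,y)$ for $s$ slightly larger than $t$. Expanding both sides at $\tilde x$ and letting $s\downarrow t$, we get
\[
u(\tilde x,\tilde y)+t\,(D_xu+\l D_xv)(\tilde p)\cdot\xi\ge u(\tilde x,y)+t\,D_xu(\tilde x,y)\cdot\xi-o(|t|),
\]
which is \eqref{eq:wedge}. We now combine \eqref{eq:wedge} with the inequality obtained by exchanging $p$ and $\tilde p$. Expanding each of them to first order, and their sum to second order, we find
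\begin{gather}
|\beta-\l(p)\alpha|\le C|\Delta|^2+o(1)|\alpha|,\label{eq:ab}\\
(D_{xy}u+\l D_{xy}v)(p)(\Delta x,\Delta y)\ge-o(1)\,d(p,\tilde p)^2.\label{eq:mon}
\end{gather}

\step{Step 2: Embedding into the Heisenberg group.} Let $\bar\l:=\l(\bar p)$, take $\l'>\bar\l$ close to $\bar\l$, and consider the one-form
\[
\tau:=D_yu\cdot dy-\l'D_xv\cdot dx
\]
on $\R^{2m+2}$. With $\mathcal B:=D_{xy}u+\l'D_{xy}v$ we have $d\tau((\xi,\eta),(\tilde\xi,\tilde\eta))=\mathcal B(\xi,\tilde\eta)-\mathcal B(\tilde\xi,\eta)$. By {\bf (P3)}, $d\tau$ is nondegenerate on the $2m$-dimensional space $\mathcal D:=\ker D_xv\times\ker D_yu\subset\ker\tau$. Hence $\tau\wedge(d\tau)^m\ne0$, while $\tau\wedge(d\tau)^{m+1}=0$ for reasons of degree. By the Pfaff--Darboux theorem \cite[Chapter II, \S3]{BCG}, there is a submersion $\Pi$ from a neighborhood of $\bar p$ into $\mathbb H^m$ with $\Pi^*\tau_0=\kappa\tau$, for a function $\kappa\neq0$. Its differential maps $\mathcal D$ isomorphically onto $\ker\tau_0\simeq\R^{2m}$, and carries $d\tau$ to a multiple of $\omega$.

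At $\bar p$, the subspace
\[
\Lambda:=\big\{(\xi,\eta)\in\mathcal D:\ \mathcal B(\tilde\xi,\eta)=-\tilde\xi\cdot\xi\ \text{ for all }\tilde\xi\in\ker D_xv\big\}
\]
is Lagrangian for $d\tau$. So it is mapped to a Lagrangian subspace $V\subset\R^{2m}$. We fix $\l'$ so close to $\bar\l$ that
\begin{equation}\label{eq:neg}
(D_{xy}u+\bar\l D_{xy}v)(\bar p)(\xi,\eta)<0\qquad\text{on }\Lambda\setminus\{0\}.
\end{equation}

For $p,\tilde p\in E$ near $\bar p$ write $(h,t):=\Pi(p)^{-1}\Pi(\tilde p)$. Then $h=O(|\Delta|)$ and
\[
t=\kappa(p)(\beta-\l'\alpha)+O(|\Delta|^2).
\]
Since $\l'\ne\bar\l$, \eqref{eq:ab} gives $|\alpha|+|\beta|\le C(|t|+|\Delta|^2)$. Since $D\Pi$ is injective on $\mathcal D$, we also have $|\Delta|\le C(|h|+|\alpha|+|\beta|)$. Therefore
\begin{equation}\label{eq:bilip}
C^{-1}d(p,\tilde p)\le|h|+|t|^{1/2}\le C\,d(p,\tilde p).
\end{equation}
We claim that, after replacing $E$ by a compact neighborhood of $\bar p$ in $E$, the set $\Pi(E)$ satisfies \eqref{eq:cone}. If not, there are pairs $p\ne\tilde p$ converging to $\bar p$ with $t=o(|h|^2)$ and $\dist(h,V)=o(|h|)$. For them $d(p,\tilde p)\le C|\Delta|$, so $\alpha,\beta=O(|\Delta|^2)$ and $\Delta/|\Delta|$ subconverges to a unit vector of $\Lambda$. Then \eqref{eq:mon} contradicts \eqref{eq:neg}.

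\step{Step 3: The blow-up of $E$.} As $f$ is locally bounded, $\gamma(\{d(p,\cdot)<r\})\le Cr^{n+1}$ for $p\in E$. By \eqref{eq:bilip}, $\Pi_\sharp(\gamma|_E)\ll\mathcal H^{n+1}$. So for $\gamma$-a.e.\ $p\in E$ the conclusion of Theorem \ref{thm:V} holds at $\Pi(p)$. Fix such a $p$, set $\l:=\l(p)$, and let $E_0$ be a Kuratowski limit of $E^{p,r}$ along some sequence $r\to0$. In the rest of the proof $u,v,a,b$ refer to the model market at $p$.

In the coordinates of the market $(p,r)$, the maps $\tilde p\mapsto(h/r,t/r^2)$ converge locally uniformly to
\[
(x,y)\mapsto\big(\iota(\zeta),\ \kappa(p)(y_n-\l'x_n)+\text{a quadratic form in }\zeta\big),\qquad\zeta:=(x',y'),
\]
where $\iota$ is a linear isomorphism. By \eqref{eq:bilip}, this map sends $E_0$ onto $H\times\R$. We identify $H$ with $\iota^{-1}(H)$. Also, \eqref{eq:wedge} becomes
\begin{equation}\label{eq:TU}
u(\tilde x,\tilde y)-u(\tilde x,y)\ge\l\big(v(\tilde x,y)-v(x,y)\big)\qquad\text{for }(x,y),(\tilde x,\tilde y)\in E_0.
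\end{equation}
With $\ell:=y_n-\l x_n$, this inequality and the symmetric one read
\[
k(\tilde\zeta,\zeta)\le\tilde\ell-\ell\le-k(\zeta,\tilde\zeta),\qquad k(\tilde\zeta,\zeta):=(a+\l b)(\tilde x',y')-a(\tilde\zeta)-\l b(\zeta).
\]
The quadratic form $k$ vanishes on the diagonal, so the two bounds differ by $O(|\tilde\zeta-\zeta|^2)$. It follows that on $E_0$ the quantity $\ell$ is a differentiable function of $\zeta\in H$, with differential $D_{\tilde\zeta}k(\zeta,\zeta)|_H$. Since $0\in E_0$, it is a quadratic form on $H$, which does not depend on the sequence. Using again $\l\neq\l'$, we conclude that $E^{p,r}$ converges, as $r\to0$, to
\[
E_0=\{(x,y):\ \zeta\in H,\ y_n=\l x_n+\ell(\zeta)\}.
\]

\step{Step 4: The blow-up is a model.} Suppose that $H$ does not project onto the $x'$-space, or onto the $y'$-space. Then one of the projections of $E_0$ lies in a hyperplane. Since $f$ and $g$ are locally bounded, $\gamma(E\cap\{d(p,\cdot)<r\})=o(r^{n+1})$. The points with this property form a $\gamma$-null set, because $\mathcal H^{n+1}(\Pi(E))<\infty$.

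So we may assume that $H=\{y'=\M x'\}$ with $\M$ invertible. Then $E_0$ is a graph over the $x$-space, on which $u$ equals a homogeneous parabola $P(x)=\l x_n+P_0(x')$. By \eqref{eq:TU}, for $(x,y)\in E_0$ the function $P-(u+\l v)(\cdot,y)$ has a minimum at $x$. Hence $E_0$ is the graph of $T_P$, $\A\ge0$, and $\A=\B\M$ is invertible. Thus $P$ is admissible.

\step{Step 5: From $E$ to $\Gamma$.} Let $p_j\in\Gamma\setminus\{p\}$ converge to $p$, and set $s_j:=d(p,p_j)$. Let $(x,y)\ne(0,0)$ be a limit point of the coordinates of $p_j$ in the market $(p,s_j)$. Since \eqref{eq:block} is an open condition, $E_0\cup\{(x,y)\}$ satisfies \eqref{eq:stab}. Comparing $(x,y)$ with the point of $E_0$ over $x-se_n$ and letting $s\downarrow0$, we get $u(x,y)\ge P(x)$. Moreover $P(z)\ge u(z,y)$ whenever $v(z,y)>v(x,y)$. As in Lemma \ref{lem:foc}, this implies \eqref{eq:foc} with $\Phi=P$, that is $y=T_P(x)$. In particular $x\ne0$ and $y\ne0$.

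Now let $r_j\to0$ and $(x_j,y_j)\in\Gamma^{p,r_j}\setminus\{0\}$, with $x_j$ or $y_j$ bounded. The corresponding points $p_j\in\Gamma$ converge to $p$, because $\Gamma$ is compact and $x_p$, $y_p$ have no other partner. By the previous paragraph, $s_j/r_j$ is bounded. Since $T_P$ commutes with the maps $\delta_r$, both sequences are bounded and $y_j-T_P(x_j)\to0$. So $p$ is regular.
\end{proof}

\section{Comparison principle and compactness}\label{sect:comp}

In this section we show that small deviations of the payoff from a smooth function are governed by the operator $L$. Results of this type for elliptic equations go back to Savin \cite{Sa}. In place of the Alexandrov--Bakelman--Pucci estimate we use potentials as barriers, as in Landis' growth lemma \cite{La}. These barriers can be used only if they are smooth at a certain small scale $\rho$, and a separate assumption is needed at that scale. A two-scale argument of this kind appears in \cite{DS}.

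Consider a sequence of markets $(u_j,v_j,f_j,g_j)$ on domains exhausting $\R^n$, with operators $F_j$ and stable matchings $\gamma_j$ with compact supports $\Gamma_j$. We are also given a sequence of models converging to a model, with parabolas $P_j$ and operators $L_j$. Finally we are given smooth functions $\Phi_j$ and positive numbers $\e_j,\rho_j\to0$ with $\e_j\le C\rho_j^{4/3}$. The map $T_{P_j}$, the fields $Z_i$ and the group law always refer to the $j$-th model, and we solve \eqref{eq:foc} near the solution given by this model. We assume the following.
\begin{enumerate}
\item[{\bf (H1)}] On every bounded set, $u_j,v_j,f_j,g_j,\Phi_j$ differ from the data of the $j$-th model and from $P_j$ by $O(\rho_j^{4/3})$ in $C^4$.
\item[{\bf (H2)}] If $(x,y)\in\Gamma_j$ with $x\in Q_1$ or $y\in T_{P_j}(Q_1)$, then $|y-T_{P_j}(x)|\le o(1)$, uniformly. For $x\in Q_1$, the maximum $w_j^+(x)$ and the minimum $w_j^-(x)$ of $(u_j(x,y)-\Phi_j(x))/\e_j$ over the partners $y$ of $x$ lie in $[-1,1]$.
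\item[{\bf (H3)}] $F_j[\Phi_j]=\e_j(R_j+o(1))$ uniformly in $Q_1$, where $R_j$ is a polynomial of degree at most $N$.
\item[{\bf (H4)}] There are $h_j\to0$ such that, for every $C$, we have $w_j^-(z+h_je_n)\ge w_j^+(x)-o(1)$, uniformly for $x\in Q_{3/4}$ and $\|x^{-1}\circ z\|\le C\rho_j$.
\end{enumerate}

A sequence of smooth functions $\varphi_j$ on $\R^n$ is a \emph{test sequence} if, on every bounded set,
\[
|\varphi_j|+|D\varphi_j|+|D^2\varphi_j(Z,Z')|\le C\Lambda_j\qquad\text{for }Z,Z'\in\{Z_1,\dots,Z_m,\rho_je_n\},
\]
where $\Lambda_j:=|\log\rho_j|$.

\begin{lemma}\label{lem:test}
Let $\varphi_j$ be a test sequence and $\Psi_j:=\Phi_j+\e_j\varphi_j$. For $j$ large, the map $T_{\Psi_j}$ of the $j$-th market is defined on $Q_1$, $T_{\Psi_j}-T_{P_j}\to0$ uniformly, and
\begin{equation}\label{eq:lin}
F_j[\Psi_j]=\e_j\big(R_j+L_j\varphi_j+o(1)\big)\qquad\text{in }Q_1.
\end{equation}
Moreover, if $x\ne z$ are points of $Q_1$ and $y=T_{\Psi_j}(x)$, then
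\begin{equation}\label{eq:strict}
v_j(z,y)\ge v_j(x,y)\qquad\Longrightarrow\qquad\Psi_j(z)>u_j(z,y).
\end{equation}
In particular $T_{\Psi_j}$ is injective on $Q_1$.
\end{lemma}

\begin{proof}
We drop the index $j$. By {\bf (H1)} and the implicit function theorem, $T_\Psi-T_P=O(\rho^{4/3}\Lambda)$. So the vectors $\xi_i$ at $(x,T_\Psi(x))$ satisfy
\begin{equation}\label{eq:tilt}
\xi_i-Z_i=O(\rho^{4/3}\Lambda)e_n,\qquad D^2\varphi(\xi_i,\xi_k)=D^2\varphi(Z_i,Z_k)+O(\rho^{1/3}\Lambda^2).
\end{equation}
By \eqref{eq:jac} we can write $F[\Phi+\psi]=G\big(x,\psi,D\psi,[D^2\psi(\xi_i,\xi_k)]\big)$, where $G(x,\cdot)$ is bounded in $C^2$ near the origin. Its differential at the origin differs by $O(\rho^{4/3})$ from that of the corresponding function for the model, which defines $L$. Hence
\[
F[\Psi]=F[\Phi]+\e L\varphi+O\big(\e^2\Lambda^2+\e\rho^{1/3}\Lambda^2\big),
\]
and \eqref{eq:lin} follows from {\bf (H3)}.

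We turn to \eqref{eq:strict}. On any bounded set, $\p_nv(\cdot,y)\to1$ and $\p_n(\Psi-u(\cdot,y))\to\l>0$. So we may assume $\zeta:=z'-x'\ne0$. Let $\sigma(t)$, $0\le t\le1$, be the curve over $x'+t\zeta$ on which $v(\cdot,y)=v(x,y)$. It suffices to show that $\Theta(t):=(\Psi-u(\cdot,y))(\sigma(t))$ is positive at $t=1$. By \eqref{eq:foc}, $\Theta(0)=\Theta'(0)=0$. By {\bf (H1)}, the second derivative of $(\Phi-u(\cdot,y))(\sigma(t))$ is $\A\zeta\cdot\zeta+o(|\zeta|^2)$.

To estimate the contribution of $\varphi$, let $\sigma_0$ solve $\dot\sigma_0=\sum\zeta_iZ_i(\sigma_0)+se_n$ with $\sigma_0(0)=x$, where the constant $s$ is chosen so that $\dot\sigma_0(0)=\dot\sigma(0)$. By \eqref{eq:tilt}, $|s|\le\rho|\zeta|$. Both curves have acceleration $O(|\zeta|^2)$. Thus $|(\varphi\circ\sigma_0)''|\le C\Lambda|\zeta|^2$ and $|\sigma(1)-\sigma_0(1)|\le C|\zeta|^2$, which gives
\[
|\varphi(\sigma(1))-\varphi(x)-D\varphi(x)\cdot\dot\sigma(0)|\le C\Lambda|\zeta|^2.
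\]
Since $\e\Lambda\to0$, we get $\Theta(1)=\frac12\A\zeta\cdot\zeta+o(|\zeta|^2)>0$.

Finally, two distinct points with the same image would contradict \eqref{eq:strict} in one of the two orders.
\end{proof}

The proof of the comparison principle adapts Knuth's decomposition lemma for two stable matchings (see \cite[Chapter 2]{RS}): the agents on one side who prefer the first matching are matched with agents who prefer the second.

\begin{proposition}[Comparison principle]\label{prop:comp}
Let $\Omega'\subset\subset\Omega\subset\subset Q_1$ be open sets, $c>0$, and $\varphi_j$ a test sequence.
\begin{enumerate}
\item[{\rm (i)}] If $w_j^+<\varphi_j$ in $\Omega\setminus\Omega'$ and $L_j\varphi_j+R_j\le-c$ in $\Omega\cap\{w_j^+\ge\varphi_j\}$, then $w_j^+\le\varphi_j$ in $\Omega$ for $j$ large.
\item[{\rm (ii)}] If $w_j^->\varphi_j$ in $\Omega\setminus\Omega'$ and $L_j\varphi_j+R_j\ge c$ in $\Omega\cap\{w_j^-\le\varphi_j\}$, then $w_j^-\ge\varphi_j$ in $\Omega$ for $j$ large.
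\end{enumerate}
\end{proposition}

\begin{proof}
Again we drop the index $j$. If (i) fails for arbitrarily large $j$, we can choose $s\in(0,1)$ such that, with $\Psi:=\Phi+\e(\varphi+s)$, the set
\[
S:=\{(x,y)\in\Gamma:\ x\in\Omega,\ u(x,y)>\Psi(x)\}
\]
is nonempty and $\gamma(\{x\in\Omega,\ u=\Psi\})=0$. Being relatively open in $\Gamma$, $S$ has positive measure. Let $W:=\Omega\cap\{w^-\ge\varphi+s\}$, and take $(x,y)\in S$. Then $x\in\Omega'$, so by {\bf (H2)} and a degree argument $y=T_\Psi(\tilde x)$ for some $\tilde x\in\Omega$. As $u(x,y)>\Psi(x)$, we have $\tilde x\ne x$, and \eqref{eq:strict} gives $v(\tilde x,y)>v(x,y)$. By \eqref{eq:stab}, every partner of $\tilde x$ gives it utility at least $u(\tilde x,y)=\Psi(\tilde x)$. Hence $\tilde x\in W$. By the area formula and \eqref{eq:lin},
\[
\gamma(S)\le\int_{T_\Psi(W)}g\le\int_We^{F[\Psi]}f\le e^{-c\e/2}\int_Wf\le e^{-c\e/2}\gamma(S),
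\]
a contradiction.

If (ii) fails, choose in the same way $\Psi:=\Phi+\e(\varphi-s)$ and $S:=\Gamma\cap\{x\in\Omega,\ u<\Psi\}$. Let $W\subset\Omega'$ be the projection of $S$. Take $x\in W$, and let $\tilde x$ be any partner of $\tilde y:=T_\Psi(x)$. By {\bf (H2)}, $\tilde x\in\Omega$. The agent $x$ strictly prefers $\tilde y$ to one of its partners, so $v(\tilde x,\tilde y)\ge v(x,\tilde y)$ by \eqref{eq:stab}. Then $u(\tilde x,\tilde y)\le\Psi(\tilde x)$ by \eqref{eq:strict}. Since $T_\Psi$ is injective,
\[
e^{c\e/2}\gamma(S)\le e^{c\e/2}\int_Wf\le\int_{T_\Psi(W)}g\le\gamma(S),
\]
which is again impossible.
\end{proof}

\begin{proposition}\label{prop:compact}
Assume {\bf (H1)}--{\bf (H4)}. Along a subsequence, $w_j^+$ and $w_j^-$ converge locally uniformly in $Q_{1/2}$ to the same smooth function $w$. Moreover $\|w\|_{C^k(Q_{1/4})}\le C_k$, where $C_k$ depends only on $k$, $N$, and a compact set containing the limit model.
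\end{proposition}

\begin{proof}
We pass to subsequences without mention.

\step{Step 1: The polynomials $R_j$ are bounded.} There are $c=c(N,n)>0$ and a ball $B_c(x_0)\subset Q_{1/2}$ on which $|R_j|\ge c\|R_j\|_{C^0(Q_1)}$. Suppose for instance that $R_j\le0$ there, and let $\varphi:=-2+16|x-x_0|^2/c^2$. If $c\|R_j\|_{C^0(Q_1)}\ge\|L_j\varphi\|_{C^0(Q_1)}+1$, Proposition \ref{prop:comp}(i) gives $w_j^+(x_0)\le-2$, which is false. The other sign is excluded by (ii). Hence $|R_j|\le C_0$ in $Q_1$, with $C_0$ depending only on $N$ and on the compact set of models, and $R_j\to R$.

\step{Step 2: Barriers.} Fix $x_0\in Q_{1/2}$, and let $\K_j\to\K$ be the kernels of Lemma \ref{lem:linear}. There is a closed ball $D_1\not\ni x_0$ on which $z\mapsto\K(z^{-1}\circ x_0)$ is positive. For $s>0$ small, let $D_s$ be its image under the dilation of the limit group with center $x_0$ and ratio $s$. Suppose that $E_j$ are measurable sets contained in an $o(1)$-neighborhood of $D_s$, with $|E_j|\ge|D_s|/2$. Let $\kappa_j\ge0$ be a mollifier supported in $\{\|z\|<\rho_j\}$, obtained by a group dilation from a fixed one, and set
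\[
\chi_j:=\mathbf 1_{E_j}*\kappa_j,\qquad\psi_j:=s^{-2}\chi_j*\K_j .
\]
Then $0\le\chi_j\le1$ and $L_j\psi_j=-s^{-2}\chi_j$. By homogeneity there are $c_1,C_1>0$, independent of $s$, such that for $j$ large
\begin{equation}\label{eq:psi}
0\le\psi_j\le C_1,\qquad\psi_j\ge c_1\ \text{ in a neighborhood of $x_0$ independent of $j$.}
\end{equation}
For the same reason, given $t>0$ we have $\psi_j\le C(t)s^{n-1}$ outside $B_{t/2}(x_0)$, if $s$ is small and $j$ is large.

For fixed $s$, the functions $\psi_j$ form a test sequence. Indeed, let $\mathcal Z$ be a product of the fields $Z_i$, $\p_n$ of total weight $k$. By scaling,
\[
|\mathcal Z(\kappa_j*\K_j)(z)|\le C(\rho_j+\|z\|)^{1-n-k}.
\]
Since $|\{\|z\|<r\}|=cr^{n+1}$, on bounded sets $|\mathcal Z\psi_j|$ is at most $C$ if $k\le1$, $C\Lambda_j$ if $k=2$, and $C\rho_j^{2-k}$ if $k=3,4$. These are the required bounds.

\step{Step 3: The limit is single valued.} The closures of the unions of the graphs of $w_j^+$ and $w_j^-$ over $Q_{3/4}$ converge in the Hausdorff distance to a compact set. Let $w_*$ and $w^*$ be the extremes of its fiber over $x_0\in Q_{1/2}$, and suppose that $\sigma:=w^*-w_*>0$.

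Set $\eta:=c_1\sigma/(16C_1)$ and $\vartheta(x):=C_2|x'-x_0'|^2$, with $C_2$ so large that $L_j\vartheta\ge C_0+1$. Choose $t>0$ such that $B_t(x_0)\subset Q_{1/2}$ and, for $j$ large,
\[
w_*-\eta\le w_j^\pm\le w^*+\eta,\qquad\vartheta\le\eta/2\qquad\text{in }B_t(x_0).
\]
Then choose $s$ so small that $D_s\subset B_{t/2}(x_0)$ and $\sigma C(t)s^{n-1}/(4C_1)<\eta/2$. Define
\[
A_j:=Q_{3/4}\cap\{w_j^+\ge w_*+\sigma/2\},\qquad A_j':=\{z:\ \|z^{-1}\circ x\|<\rho_j\text{ for some }x\in A_j\}.
\]

Assume first that $|D_s\cap A_j'|\ge|D_s|/2$, and apply Step 2 to $E_j:=(D_s\cap A_j')+h_je_n$. By {\bf (H4)}, $w_j^-\ge w_*+\sigma/2-o(1)$ on $\{\chi_j>0\}$. So the function
\[
\varphi_j:=w_*-2\eta+\vartheta+\frac{\sigma}{4C_1}\psi_j
\]
lies strictly below $w_j^-$ on $\{\chi_j>0\}$ and on $B_t(x_0)\setminus B_{t/2}(x_0)$. Where $\chi_j=0$ it satisfies $L_j\varphi_j+R_j\ge1$. By Proposition \ref{prop:comp}(ii) and \eqref{eq:psi}, $w_j^-\ge w_*+2\eta$ in a fixed neighborhood of $x_0$. This contradicts the definition of $w_*$.

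Otherwise, apply Step 2 to $E_j:=D_s\setminus A_j'$. Now $w_j^+<w^*-\sigma/2$ on $\{\chi_j>0\}$. Proposition \ref{prop:comp}(i), with $\varphi_j:=w^*+2\eta-\vartheta-\sigma\psi_j/(4C_1)$, gives $w_j^+\le w^*-2\eta$ near $x_0$. This contradicts the definition of $w^*$.

Hence $w_*=w^*$ at every point of $Q_{1/2}$, so $w_j^\pm$ converge locally uniformly there to a continuous function $w$.

\step{Step 4: The limit equation.} Suppose that a smooth $\varphi$ touches $w$ strictly from above at a point where $L\varphi+R<0$. Then Proposition \ref{prop:comp}(i), applied in a small ball to $\varphi$ minus a small constant, gives a contradiction. Touching from below is handled by (ii). So $Lw+R=0$ in the viscosity sense, with $|w|\le1$ and $|R|\le C_0$, and Lemma \ref{lem:linear}(a) concludes the proof.
\end{proof}

\section{Improvement of flatness and $C^\infty$ regularity}\label{sect:reg}

\begin{theorem}\label{thm:reg}
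Under the assumptions of Theorem \ref{thm:main}, let $\bar p=(\bar x,\bar y)$ be a regular point. Then there is a smooth diffeomorphism $T:\U\to\mathcal V$ between neighborhoods of $\bar x$ and $\bar y$ such that, for every $x\in\U$, the points $x$ and $T(x)$ are each other's only partner.
\end{theorem}

\begin{proof}
Let $\bar P$ be the parabola associated with $\bar p$. Let $p\in\Gamma$ be near $\bar p$, and let $P$ be admissible for the model market at $p$. We say that $(p,r)$ is \emph{$(P,\e)$-flat} if every $(x,y)\in\Gamma^{p,r}$ with $x\in Q_1$ or $y\in T_P(Q_1)$ satisfies
\begin{equation}\label{eq:flat}
|y-T_P(x)|\le\e^{1/3},\qquad|u^{p,r}(x,y)-P(x)|\le\e.
\end{equation}
Since $0\in\Gamma^{p,r}$, this implies $P-P^h=O(\e^{1/3})$.

\step{Step 1: Improvement of flatness.} We claim that there are $\theta\in(0,1/8)$ and $\eta,C>0$ with the following property. If $(p,r)$ is $(P,\e)$-flat, $r\le\e^2$, and $|p-\bar p|+|P^h-\bar P|+\e\le\eta$, then $(p,\theta r)$ is $(P',\theta^{1/2}\e)$-flat for some $P'$ with $|(P')^h-P^h|\le C\e$.

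The constants $\theta$ and $C$ will depend only on the constant $C_3$ of Proposition \ref{prop:compact}. It is enough to prove the conclusion along a subsequence of any sequence $(p_j,r_j,P_j,\e_j)$ as above with $\eta_j\to0$. We apply that proposition to the markets $(p_j,r_j)$, with $\Phi_j:=P_j$ and $\rho_j:=\e_j^{3/4}$, and drop the index $j$. The market differs from its model by $O(r)=O(\e^2)$. This gives {\bf (H1)} and, by Lemma \ref{lem:L}, {\bf (H3)} with $N=0$. Flatness gives {\bf (H2)}.

To check {\bf (H4)}, take $h:=\e^{25/24}$, $x\in Q_{3/4}$, and a partner $y$ of $x$. By \eqref{eq:flat}, the derivatives of $v(\cdot,y)$ and of $P-u(\cdot,y)$ at $x$ in the directions $Z_i$ are $O(\e^{1/3})$. If $\|x^{-1}\circ z\|\le C\rho$, then by \eqref{eq:gauge} both functions change by $O(\e^{1/3}\rho+\rho^2)=o(h)$ between $x$ and $z$. So $z^+:=z+he_n$ satisfies $v(z^+,y)>v(x,y)$. By \eqref{eq:stab},
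\[
\e\,w^-(z^+)\ge u(z^+,y)-P(z^+)\ge u(x,y)-P(x)-Ch .
\]
As $h=o(\e)$, this is {\bf (H4)}.

Let $w$ be the limit, and let $W$ be the parabola formed by the terms of weight at most two in its Taylor expansion at the origin. Then $|w-W|\le C\theta^3\le\theta^{5/2}/2$ in $Q_{2\theta}$, if $\theta$ is small. Set
\[
P':=\theta^{-2}(P+\e W)\circ\delta_\theta .
\]
Since $T_{P+\e W}-T_P=O(\e)$, every pair $(x,y)\in\Gamma^{p,r}$ involved in the flatness of $(p,\theta r)$ has $x\in Q_{2\theta}$. So the second inequality in \eqref{eq:flat} holds at the new scale for $j$ large.

For the first one, restrict $P-u(\cdot,y)$ to the level set of $v(\cdot,y)$ through $x$, seen as a graph over $x'$. This function has bounded second derivatives and is at most $\e$ at $x$. By \eqref{eq:stab} and \eqref{eq:flat}, it is at least $-\e$ in a fixed neighborhood of $x$. Hence its gradient at $x$, which equals $\B(T_P(x)'-y')+O(r)$, is $O(\e^{1/2})$. Together with $|u(x,y)-P(x)|\le\e$, this gives $|y-T_P(x)|\le C\e^{1/2}$. After rescaling the error is at most $C\theta^{-2}\e^{1/2}\le(\theta^{1/2}\e)^{1/3}$, and the claim is proved.

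\step{Step 2: Iteration.} Fix $\e_0$ with $\e_0+C\e_0/(1-\theta^{1/2})\le\eta/2$. Since $\bar p$ is regular, there is $r_0\le\e_0^2$ such that \eqref{eq:flat} holds for $(\bar p,r_0)$ and $\bar P$, with $\e_0/2$ and $Q_2$ in place of $\e$ and $Q_1$. By continuity, $(p,r_0)$ is $(\bar P,\e_0)$-flat for all $p\in\Gamma$ near $\bar p$. The condition $r\le\e^2$ is preserved by Step 1, which can therefore be iterated. Filling in the intermediate scales, we find that
\begin{equation}\label{eq:allscales}
(p,r)\text{ is }(P_{p,r},Cr^{1/2})\text{-flat for all $p\in\Gamma$ near $\bar p$ and all $r\le r_0$},
\end{equation}
with the corresponding models in a compact set.

Letting $r\to0$, we see that $x_p$ and $y_p$ have no other partner. As $\Gamma$ is compact, all partners of points near $\bar x$ are near $\bar y$. So on a neighborhood $\U$ of $\bar x$ there is a continuous injective map $T$ such that $x$ and $T(x)$ are each other's only partner. Set $U(x):=u(x,T(x))$.

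\step{Step 3: The payoff is smooth.} Fix an integer $K\ge3$. For $x\in\U$ and $p=(x,T(x))$, let $e(x,r)$ be the distance of $U$ from the polynomials of degree at most $K$, in the uniform norm on $x+I_pQ_r$. By \eqref{eq:allscales}, the estimate
\begin{equation}\label{eq:Emu}
e(x,r)\le Cr^\mu\qquad\text{for small $r$, locally uniformly in $x\in\U$,}
\end{equation}
holds with $\mu=5/2$. We show that if it holds with some $\mu\ge5/2$ and $\nu:=\mu+1/8\le K$, then it holds with $\nu$. For this it suffices to find $\theta\in(0,1/4)$ such that
\begin{equation}\label{eq:decay}
e(x,\theta r)\le\theta^\nu\max\{e(x,r),r^\nu\}
\end{equation}
for $x$ in a given compact set and $r$ small.

Suppose that \eqref{eq:decay} fails for points $x_j$ in this set and radii $r_j\to0$. We work in the markets $(p_j,r_j)$, with $p_j:=(x_j,T(x_j))$ and $P_j:=P_{p_j,r_j}$. Let $\Phi_j$ be an optimal polynomial for $e(x_j,r_j)$, normalized and rescaled in the same way as $u$. Dropping the index, set
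\[
\e:=r^{-2}\max\{e(x,r),r^\nu\},\qquad\rho:=r^{3/8}.
\]
Then $r^{\nu-2}\le\e\le Cr^{1/2}=C\rho^{4/3}$. By \eqref{eq:allscales}, {\bf (H2)} holds and the coefficients of $\Phi-P$ are $O(r^{1/2})$, which gives {\bf (H1)}.

To check {\bf (H3)}, let $t:=r^{1/(4K)}$ and $\tilde\Phi:=t^2\Phi\circ\delta_{1/t}$. The monomials of $\Phi$ have weight at most $2K$, so $\tilde\Phi-P^h\to0$. Let $\tilde F$ be the operator of the market $(p,r/t)$. Then $\tilde F[\tilde\Phi]$ is bounded in $C^k(Q_1)$ for every $k$, and $F[\Phi]=\tilde F[\tilde\Phi]\circ\delta_t$. By Taylor's formula, $F[\Phi]$ is a polynomial of degree at most $N:=4K^2$, up to an error $O(t^N)=O(r^K)=o(\e)$.

We check {\bf (H4)} with $h=0$; note that $w_j^+=w_j^-=:w_j$. Let $\tilde x\in Q_{3/4}$, and let $\tilde p$ be the corresponding point of $\Gamma$. Since $|\tilde p-p|\le Cr$, the linear map $\mathcal L:=\delta_r^{-1}I_p^{-1}I_{\tilde p}\delta_r$ is bounded together with its inverse. Apply \eqref{eq:Emu} at $\tilde p$. For $s$ below a fixed constant, it shows that on $\tilde x+\mathcal LQ_s$ the function $w_j$ is within $Cr^{-1/8}s^\mu$ of a polynomial of degree at most $K$. Such a polynomial, if bounded by $M$ on $Q_s$, oscillates by at most $CMs_1/s$ on $Q_{s_1}$. Summing over dyadic values of $s$, we find that $w_j$ oscillates by at most $Cr^{-1/8}s_1$ on $\tilde x+\mathcal LQ_{s_1}$. For $s_1=C'\rho^{1/2}$ this set contains all $z$ with $\|\tilde x^{-1}\circ z\|\le C\rho$, and the oscillation is $O(r^{1/16})$.

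By Proposition \ref{prop:compact}, $w_j$ subconverges to a function which differs from its Taylor polynomial of degree $K$ by at most $C\theta^{K+1}$ in $Q_\theta$. Here $C$ does not depend on $\theta$ or on the sequence. If $\theta$ was chosen with $C\theta^{K+1}\le\theta^\nu/2$, then \eqref{eq:decay} holds for some large $j$, a contradiction.

Hence \eqref{eq:Emu} holds with $\mu=K$. The set $x+I_pQ_r$ contains the ball $B_{cr^2}(x)$, so on balls of radius $s$ the function $U$ is within $Cs^{K/2}$ of a polynomial of degree at most $K$. By Campanato's characterization \cite{Cam}, $U\in C^k(\U)$ for all $k<K/2$. Since $K$ is arbitrary, $U$ is smooth.

\step{Step 4: The map is a diffeomorphism.} By \eqref{eq:stab}, $U(z)\ge u(z,T(x))$ whenever $v(z,T(x))>v(x,T(x))$. So \eqref{eq:foc} holds with $\Phi=U$, $y=T(x)$, and a multiplier $\l(x)$, which is continuous because $D_xv\neq0$. The rescalings of $U$ at $\bar p$ converge to $\bar P$, hence $\l(\bar x)=\p_n\bar P>0$. Therefore, after shrinking $\U$, the map $T=T_U$ is smooth. Since $x$ and $T(x)$ have no other partner, $\int_{T(A)}g=\int_Af$ for every Borel set $A\subset\U$. By the area formula $g(T)|\det DT|=f>0$, so $T$ is a diffeomorphism onto the open set $\mathcal V:=T(\U)$.
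\end{proof}

\begin{thebibliography}{99}

\bibitem{AL} E. M. Azevedo, J. D. Leshno, A supply and demand framework for two-sided matching markets, \emph{J. Polit. Econ.} 124 (2016).

\bibitem{Br} Y. Brenier, Polar factorization and monotone rearrangement of vector-valued functions, \emph{Comm. Pure Appl. Math.} 44 (1991).

\bibitem{BCG} R. L. Bryant, S. S. Chern, R. B. Gardner, H. L. Goldschmidt, P. A. Griffiths, \emph{Exterior differential systems}, Springer, 1991.

\bibitem{Ca} L. A. Caffarelli, The regularity of mappings with a convex potential, \emph{J. Amer. Math. Soc.} 5 (1992).

\bibitem{Cam} S. Campanato, Propriet\`a di una famiglia di spazi funzionali, \emph{Ann. Scuola Norm. Sup. Pisa} 18 (1964).

\bibitem{CC} Y. Chabrillac, J.-P. Crouzeix, Continuity and differentiability properties of monotone real functions of several real variables, \emph{Math. Programming Stud.} 30 (1987).

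\bibitem{CMN} P.-A. Chiappori, R. J. McCann, L. P. Nesheim, Hedonic price equilibria, stable matching, and optimal transport: equivalence, topology, and uniqueness, \emph{Econom. Theory} 42 (2010).

\bibitem{DF} G. De Philippis, A. Figalli, Partial regularity for optimal transport maps, \emph{Publ. Math. Inst. Hautes \'Etudes Sci.} 121 (2015).

\bibitem{DS} D. De Silva, O. Savin, Quasi-Harnack inequality, \emph{Amer. J. Math.} 143 (2021).

\bibitem{ERS} F. Echenique, J. Root, F. Sandomirskiy, Stable matching as transport: a welfarist perspective on market design, arXiv:2402.13378.

\bibitem{Fi} A. Figalli, Regularity properties of optimal maps between nonconvex domains in the plane, \emph{Comm. Partial Differential Equations} 35 (2010).

\bibitem{FK} A. Figalli, Y.-H. Kim, Partial regularity of Brenier solutions of the Monge--Amp\`ere equation, \emph{Discrete Contin. Dyn. Syst.} 28 (2010).

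\bibitem{Fo} G. B. Folland, Subelliptic estimates and function spaces on nilpotent Lie groups, \emph{Ark. Mat.} 13 (1975).

\bibitem{FS} B. Franchi, R. Serapioni, Intrinsic Lipschitz graphs within Carnot groups, \emph{J. Geom. Anal.} 26 (2016).

\bibitem{GS} D. Gale, L. S. Shapley, College admissions and the stability of marriage, \emph{Amer. Math. Monthly} 69 (1962).

\bibitem{GK} M. Greinecker, C. Kah, Pairwise stable matching in large economies, \emph{Econometrica} 89 (2021).

\bibitem{GuK} N. Guillen, J. Kitagawa, Pointwise estimates and regularity in geometric optics and other generated Jacobian equations, \emph{Comm. Pure Appl. Math.} 70 (2017).

\bibitem{Ho} L. H\"ormander, Hypoelliptic second order differential equations, \emph{Acta Math.} 119 (1967).

\bibitem{Is} H. Ishii, On the equivalence of two notions of weak solutions, viscosity solutions and distribution solutions, \emph{Funkcial. Ekvac.} 38 (1995).

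\bibitem{Jh} Y. Jhaveri, Partial regularity of solutions to the second boundary value problem for generated Jacobian equations, \emph{Methods Appl. Anal.} 24 (2017).

\bibitem{La} E. M. Landis, \emph{Second order equations of elliptic and parabolic type}, Amer. Math. Soc., 1998.

\bibitem{Lo} G. Loeper, On the regularity of solutions of optimal transportation problems, \emph{Acta Math.} 202 (2009).

\bibitem{MTW} X.-N. Ma, N. S. Trudinger, X.-J. Wang, Regularity of potential functions of the optimal transportation problem, \emph{Arch. Ration. Mech. Anal.} 177 (2005).

\bibitem{MPW} R. J. McCann, B. Pass, M. Warren, Rectifiability of optimal transportation plans, \emph{Canad. J. Math.} 64 (2012).

\bibitem{NS} G. N\"oldeke, L. Samuelson, The implementation duality, \emph{Econometrica} 86 (2018).

\bibitem{RS} A. E. Roth, M. Sotomayor, \emph{Two-sided matching}, Cambridge University Press, 1990.

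\bibitem{Sa} O. Savin, Small perturbation solutions for elliptic equations, \emph{Comm. Partial Differential Equations} 32 (2007).

\bibitem{Vi} D. Vittone, Lipschitz graphs and currents in Heisenberg groups, \emph{Forum Math. Sigma} 10 (2022).

\end{thebibliography}

\end{document}
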